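\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\ep}{\varepsilon}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[]{Volume and Stability of Einstein Metrics on Twisted Doubles of K\"ahler Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Dehn surgery theorem for cusps of K\"ahler-Einstein surfaces. Two oppositely oriented copies of a rigid surface, joined along a cusp of positive degree with a large twist, carry a negative Einstein metric. This metric is a local maximum of the Yamabe constant, and its volume is computed asymptotically. As an application, there is a closed simply connected 4-manifold which admits positive scalar curvature and carries infinitely many stable Einstein metrics of negative scalar curvature.
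\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction.}

If $g$ is an Einstein metric with $\Ric=-g$ on a closed oriented 4-manifold $X$, the Chern-Gauss-Bonnet theorem reduces to
\begin{equation}\label{e0.1}
\frac{1}{8\pi^2}\int_X|W|^2=\chi(X)-\frac{1}{12\pi^2}\vol(X,g),
\end{equation}
where $W$ is the Weyl curvature. Anderson \cite{A1} showed that this relation persists for asymptotically hyperbolic Einstein metrics, once the volume is renormalized. In the hyperbolic case, he suggested that the renormalized volume may play the role of the volume in Thurston's theory of 3-manifolds.

Two facts stand out in dimension 3. First, a cusp can be closed in infinitely many ways, and the resulting volumes approach that of the cusped manifold from below. Second, by Perelman's work, a closed hyperbolic metric has least volume among metrics with the same lower bound on the scalar curvature $s$. It is this which makes the hyperbolic metric a canonical geometry for the manifold.

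We consider these two facts for closed Einstein 4-manifolds. Call $g$ as above \emph{stable} if it is a local maximum of the Yamabe constant in the $C^\infty$ topology. In that case, all metrics $g'$ near $g$ satisfy
\begin{equation}\label{e0.2}
s_{g'}\geq-4\quad\Longrightarrow\quad\vol(X,g')\geq\vol(X,g).
\end{equation}
The local maxima are also the dynamically stable fixed points of the normalized Ricci flow, cf.\ Kr\"oncke \cite{Kr}.

K\"ahler-Einstein metrics are stable, and in fact satisfy \eqref{e0.2} for all $g'$, by LeBrun \cite{L}; see also \cite{DWW}. The other standard sources of negative Einstein metrics are locally symmetric spaces, the Dehn fillings of real hyperbolic cusps due to Anderson and Bamler \cite{A2}, \cite{Ba}, and the branched covers of Fine and Premoselli \cite{FP}. These manifolds are aspherical. Neither they nor the surfaces of general type admit positive scalar curvature. One might therefore hope that stability singles out the Einstein metrics which reflect the topology, as in dimension 3.

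We give a new construction of compact Einstein 4-manifolds, for which the first fact holds and this hope fails. Let $S$ be a projective surface and $D\subset S$ an irreducible curve, with $S\setminus D$ smooth. Near each point of $D$, suppose that $(S,D)$ has the form $(\mathbb C^2,\{w=0\})/\mathbb Z_m$, where $\mathbb Z_m$ acts linearly, and freely away from the origin. (The case where $S$ and $D$ are smooth is included.) We treat $S$ and $D$ as orbifolds, and call the pair \emph{admissible} if
\begin{equation}\label{e0.3}
K_S+D\ \text{ is ample},\qquad d=D^2>0,\qquad H^1(S,T_S(-\log D))=0.
\end{equation}
The first condition gives a complete K\"ahler-Einstein metric $g_{KE}$ of finite volume on $S\setminus D$, whose cusp is locally asymptotic to $H^2\times H^2$. The last says that the pair is infinitesimally rigid.

The manifold $S\setminus D$ is the interior of a compact manifold $M$, whose boundary $Y$ is a Seifert circle bundle over $D$. A class $f\in H^1(D,\mathbb Z)$ is represented by a map $u:D\to S^1$. Rotating each fiber by the value of $u$ defines a diffeomorphism $\phi_f$ of $Y$, and hence a \emph{twisted double}
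$$X_f=M\cup_{\phi_f}\overline M .$$
Let $|f|$ be the $L^2$ norm of the harmonic 1-form representing $f$.

\begin{theorem}\label{t0.1}
Let $(S,D)$ be admissible, with $D$ of positive genus. For all but finitely many $f\in H^1(D,\mathbb Z)$, the manifold $X_f$ carries a stable Einstein metric $g_f$ with $\Ric=-g_f$. As $|f|\to\infty$, these metrics converge to $g_{KE}$ on compact subsets of each copy of $S\setminus D$, and
\begin{equation}\label{e0.4}
\frac{1}{4\pi^2}\vol(X_f,g_f)=(K_S+D)^2-\frac{4d^3}{27|f|^4}+o(|f|^{-4}).
\end{equation}
\end{theorem}

Formula \eqref{e0.4} is an analogue of the Neumann-Zagier formula \cite{NZ}, with $f$ in place of the filling slope. Unlike a hyperbolic cusp, however, the end of $S\setminus D$ need not carry any fundamental group into $X_f$. This leads to the second result.

\begin{theorem}\label{t0.2}
There is a closed, simply connected smooth 4-manifold $X$, with $b^+=b^-=40$, which admits a metric of positive scalar curvature and also infinitely many stable Einstein metrics with $\Ric=-g$ and pairwise distinct volumes.
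\end{theorem}

Thus the Yamabe constant of $X$ has infinitely many negative local maximum values, although its supremum is positive. In particular, stability of an Einstein 4-manifold does not determine even the sign of its Yamabe invariant. Since $b^\pm$ are even, $X$ has no almost complex structure, and none of these metrics is K\"ahler.

The closest earlier constructions are the Dehn fillings cited above and the degenerations of K\"ahler-Einstein manifolds studied by Tian \cite{T}; see also \cite{FHJ} for complex hyperbolic cusps. In a K\"ahler degeneration, two surfaces meet along a curve with normal degrees $d$ and $-d$, and the width of the neck is a free parameter. Here both degrees equal $d$, and the complex structures induce opposite orientations. This mismatch makes it favorable for the neck to open, while the twist resists. If the shortest circle in the neck has length $2\pi\ep$, the renormalized volume of the neck turns out to be, to leading order,
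\begin{equation}\label{e0.5}
V(\ep)=4\pi^2\big(|f|^2\ep^3-d\,\ep^2\big).
\end{equation}
The Einstein metric is found near the minimum of $V$. Topologically, the twist is the one familiar from Gompf's fiber sums \cite{G}. The positive Einstein metrics recently found on connected sums of $S^2\times S^2$, cf.\ \cite{O}, \cite{BL}, arise in a quite different way, from torus symmetry.

We do not know whether the metrics $g_f$ are strictly stable, or whether the manifold in Theorem \ref{t0.2} is diffeomorphic to a standard connected sum. Formula \eqref{e0.5} is derived in \S 1, Theorem \ref{t0.1} is proved in \S 2, and Theorem \ref{t0.2} in \S 3.

\section{Renormalized Volume of the Neck.}

The aim here is to construct approximate Einstein metrics on $X_f$ and compute their action. In \S 1 and \S 2, a pointwise estimate written with $O(\cdot)$ is understood to hold for each covariant derivative as well. Constants depend on $(S,D)$, but not on $f$.

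By adjunction, $D$ has an orbifold metric $g_D$ of curvature $-1$. Let $\omega_D$ be its area form and $A$ its area, and set $\kappa=2\pi d/A$. Let $\eta$ be the connection form on $Y$, of period $2\pi$ on the regular fibers, induced by a Hermitian metric of constant curvature on the normal bundle. Thus $d\eta=-\kappa\omega_D$. Let $\alpha$ be the harmonic form representing $2\pi f$, and choose $u$ with $u^{-1}du=i\alpha$. On the product of $Y$ with an interval, consider metrics
\begin{equation}\label{e1.1}
g=B\,g_D+\Theta^{-1}dx^2+\Theta(\eta+a\alpha)^2,
\end{equation}
where $B,\Theta,a$ are functions of $x$.

Complete $e^0=\sqrt\Theta(\eta+a\alpha)$ and $e^1=dx/\sqrt\Theta$ to an orthonormal coframe. For $i,j\in\{2,3\}$, let $\alpha_i$ be the corresponding $g_D$-orthonormal components of $\alpha$. The 2-form $\Omega=\sqrt\Theta\,d(\eta+a\alpha)$ has components
$$\Omega_{23}=-\kappa\sqrt\Theta/B,\qquad\Omega_{1i}=\Theta a'\alpha_i/\sqrt B .$$
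Put $\Omega^2_{\mu\nu}=\sum_\lambda\Omega_{\mu\lambda}\Omega_{\nu\lambda}$. Since $\alpha$ is harmonic, the submersion formulas \cite[Ch.\ 9]{Be} give the following components of the Ricci curvature:
\begin{equation}\label{e1.2}
\begin{split}
R_{00}&=-\frac{\Theta''}{2}-\frac{\Theta'B'}{2B}+\frac14\tr\Omega^2,\qquad
R_{11}=-\frac{\Theta''}{2}-\frac{\Theta'B'}{2B}-2\Theta\frac{(\sqrt B)''}{\sqrt B}-\frac12\Omega^2_{11},\\
R_{ij}&=-\frac{2+(\Theta B')'}{2B}\delta_{ij}-\frac12\Omega^2_{ij},\quad
R_{1i}=-\frac12\Omega^2_{1i},\quad
R_{0i}=-\frac{(\Theta^2a')'}{2\sqrt{B\Theta}}\alpha_i,\quad R_{01}=0.
\end{split}
\end{equation}
Taking the trace,
\begin{equation}\label{e1.3}
B(s+2)=2B-2-(B\Theta)''-\Theta B''+\frac{\Theta}{2B}(B'^2-\kappa^2)-\frac12\Theta^2a'^2|\alpha|^2_{g_D}.
\end{equation}
If $a'=0$ and $B'=\pm\kappa$, then \eqref{e1.2} is diagonal, with
\begin{equation}\label{e1.4}
R_{00}=R_{11}=-\frac12\Big(\frac{(B\Theta)'}{B}\Big)',\qquad
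R_{22}=R_{33}=-\frac1B-\frac{B'(B\Theta)'}{2B^2}.
\end{equation}
Hence the choice
\begin{equation}\label{e1.5}
a=0,\qquad B=1-\kappa x,\qquad B\Theta=x^2-\tfrac23\kappa x^3
\end{equation}
gives an Einstein metric $g_C$ for small $x>0$, with a cusp at $x=0$. This is the Calabi model. It is K\"ahler, with K\"ahler form $B\omega_D+dx\wedge\eta$.

The following is essentially known, cf.\ \cite{Ko}, \cite{TY} for existence and \cite{S}, \cite{RZ} for asymptotics. We include the argument, since the exponent $1+\delta$ matters.

\begin{lemma}\label{l1.1}
There is a complete K\"ahler metric $g_{KE}$ on $S\setminus D$, with $\Ric=-g_{KE}$ and volume $2\pi^2(K_S+D)^2$. For some $\delta>0$, its end may be identified with $Y\times(0,x_1]$ in such a way that
\begin{equation}\label{e1.6}
k\equiv g_{KE}-g_C=O(x^{1+\delta}).
\end{equation}
\end{lemma}

\begin{proof}
Choose an orbifold K\"ahler form $\omega_S\in2\pi c_1(K_S+D)$ restricting to $\omega_D$. Choose also a Hermitian metric on $\mathcal O(D)$ whose curvature restricts to $\kappa\omega_D$. Let $\sigma$ be a section defining $D$, scaled so that $t=-\log|\sigma|^2$ is large everywhere. With $\Theta$ as in \eqref{e1.5}, define $x(t)\sim2/t$ and $\Psi(t)$ by $dx/dt=-\Theta/2$ and $d\Psi/dt=-x$. Then
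$$\omega_0=\omega_S+\ddb\Psi(t)$$
is a complete K\"ahler form. Use a tubular neighborhood map which in local coordinates has the form $(z,w)\mapsto(z+O(|w|),w+O(|w|^2))$. Then $\omega_0$ and the complex structure differ from those of $g_C$ by $O(e^{-t/4})$.

The ratio $e^\Psi/(B\Theta)$ is constant and $g_D$ is hyperbolic. It follows that $\Ric(\omega_0)+\omega_0=\ddb F$, with $F=O(e^{-t/4})$. Since $\omega_0$ has bounded geometry on local covers, the Cheng-Yau theorem, as in \cite{Ko}, \cite{TY}, gives a solution of
$$(\omega_0+\ddb\varphi)^2=e^{\varphi+F}\omega_0^2$$
with $\varphi=O(1)$, for which $\omega_0+\ddb\varphi$ is uniformly equivalent to $\omega_0$. This is $g_{KE}$. Its volume is computed by Stokes' theorem.

Write the equation as $a^{i\bar j}\varphi_{i\bar j}-\varphi=F$, with bounded, uniformly elliptic coefficients. For small $\nu>0$, the functions $x^{\pm\nu}$ are strict supersolutions on the end. The maximum principle and Schauder estimates give $\varphi=O(x^\nu)$. The operator is therefore asymptotic to $\frac12(\Delta-2)$, where $\Delta x^\nu\sim\nu(\nu+1)x^\nu$. So the same argument applies to every $\nu<1$; take $\nu=3/4$.

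The fibers have length comparable to $x$, so the bounds on all derivatives imply that $\varphi$ differs from its fiber average $\bar\varphi$ by $O(x^N)$, for all $N$. Hence
$$(\partial_xx^2\partial_x+\Delta_D-2)\bar\varphi=O(x^{3/2}).$$
The indicial roots for the mean of $\bar\varphi$ over $D$ are $1$ and $-2$. Thus this mean is $c_0x+O(x^{3/2})$ for some constant $c_0$. The $L^2(D)$ norm $n(x)$ of the remaining part satisfies
$$(\partial_xx^2\partial_x-2-\lambda_1(D))\,n\geq-Cx^{3/2},$$
and so $n\leq Cx^{1+\delta}$ for small $\delta>0$. By elliptic estimates, $\varphi=c_0x+O(x^{1+\delta})$. Finally, $\Psi(t)+c_0x=\Psi(t-c_0)+O(x^2)$, so the term $c_0x$ is removed by rescaling $\sigma$.
\end{proof}

We now join two such cusps. Let $|f|$ be large, and set
$$\ep_0=\frac{2d}{3|f|^2}.$$
The metrics depend on a parameter $p=(\ep,\theta)$ in the compact annulus $[\frac12\ep_0,\frac32\ep_0]\times\mathbb R/2\pi\mathbb Z$. Observe that $\alpha=O(\ep^{-1/2})$ on $D$, since the harmonic forms make up a finite dimensional space.

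Start with $Y\times[-x_1,x_1]$. Identify the half $x<0$ with the end of one copy of $S\setminus D$ by $(y,x)\mapsto(y,-x)$. Identify the half $x>0$ with the end of another by $(y,x)\mapsto(e^{i\theta}u\cdot y,x)$. The resulting closed manifold is $X_f$. The second map pulls $\eta$ back to $\eta+\alpha$. We regard $g_C$ and $k$ as tensors on both halves.

Fix a smooth even function $\chi_0$, with values in $[0,1]$, equal to 1 on $[-1,1]$ and to 0 outside $[-2,2]$. Fix also a smooth even function $b_0$, equal to $|x|$ for $|x|\geq1$. Put $\chi=\chi_0(x/\sqrt{\ep_0})$ and $b=\ep_0b_0(x/\ep_0)$. Let $m_p$ be the metric \eqref{e1.1} with
\begin{equation}\label{e1.7}
B=1-\kappa b,\qquad B\Theta=x^2-\tfrac23\kappa b^3+\ep^2\chi,\qquad a'=c_\ep\,\chi\,\Theta^{-2},
\end{equation}
where $c_\ep$ is chosen so that $a$ increases from 0 to 1. Writing $\rho=(x^2+\ep^2)^{1/2}$, we have
\begin{equation}\label{e1.8}
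\Theta=\rho^2(1+O(\rho)),\qquad c_\ep=\tfrac2\pi\ep^3(1+O(\sqrt\ep)),\qquad\Omega_{1i}=O(\ep^{5/2}\rho^{-2}).
\end{equation}
The approximate solution is
$$g_p=m_p+(1-\chi_0(x/\ep_0))\,k .$$
It equals $g_{KE}$ for $|x|\geq2\sqrt{\ep_0}$, and so extends over $X_f$. By \eqref{e1.8}, its connection and curvature in the coframe $e^\mu$ differ by $O(\rho+\sqrt\ep)$ from those of the product
\begin{equation}\label{e1.9}
g_D+\rho^{-2}dx^2+\rho^2d\vartheta^2
\end{equation}
of $D$ with a hyperbolic collar. In particular, the curvature of $g_p$ is $O(1)$. Unit balls have volume at least $c\ep$.

Set $E(g)=\Ric_g+g$, and define the action
$$\cS(g)=\int(s+2)\,dvol_g .$$
Its critical points are the solutions of $E=0$, and for these $\cS=-2\vol$.

\begin{proposition}\label{p1.2}
The tensor $E(g_p)$ is $O(\ep)$ and is supported in $\{|x|\leq2\sqrt{\ep_0}\}$. With $V$ as in \eqref{e0.5}, we have, uniformly in $p$,
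\begin{equation}\label{e1.10}
-\tfrac12\cS(g_p)=4\pi^2(K_S+D)^2+V(\ep)+o(\ep^2).
\end{equation}
\end{proposition}

\begin{proof}
Consider first $m_p$, on $|x|\leq2\sqrt{\ep_0}$. There $\Omega=O(\sqrt\ep)$, and $R_{0i}=O(\ep^{3/2})$ because $\Theta^2a'=c_\ep\chi$. Thus the terms in \eqref{e1.2} involving $\alpha$ are $O(\ep)$. On $|x|\leq\ep_0$, the other terms agree with those of \eqref{e1.9} up to $O(\ep)$. On $|x|\geq\ep_0$ they are given by \eqref{e1.4}, and the only errors come from $\ep^2\chi'$ and $\ep^2\chi''$. Hence $E(m_p)=O(\ep)$.

Next, integrate \eqref{e1.3} for $m_p$, and subtract the corresponding integrals for $g_C$ on the two halves. The terms $(B\Theta)''$ cancel, since $(B\Theta)'\to0$ at the cusp of $g_C$. The term containing $B'^2-\kappa^2$ contributes $O(\ep^3)$. The terms $2B$ and $-\Theta B''$ contribute $2\pi A$ times
$$\kappa\int\big((x^2+\ep^2)b''-2(b-|x|)\big)dx+O(\ep^3)=2\kappa\ep^2+O(\ep^3).$$
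Here we have used $\int b''=2$ and $\int x^2b''=2\int(b-|x|)$. The last term in \eqref{e1.3} contributes
$$-\pi\|\alpha\|^2_{L^2}\int\Theta^2a'^2dx=-8\pi^2|f|^2\ep^3(1+o(1)).$$
Since $\kappa A=2\pi d$, the total is $-2V(\ep)+o(\ep^2)$.

It remains to account for $k$. Let $\mathcal F$ denote either $E$ or the integrand of $\cS$, and consider the second difference
$$\mathcal F(g_p)-\mathcal F(m_p)-\mathcal F(g_{KE})+\mathcal F(g_C).$$
On $2\ep_0\leq|x|\leq2\sqrt{\ep_0}$, we have $m_p-g_C=O(\ep^2x^{-2})$. By \eqref{e1.6}, the second difference is $O(\ep^2|x|^{\delta-1})$ there. This is $O(\ep)$, with integral $O(\ep^{2+\delta/2})$. On $|x|\leq2\ep_0$, each of the two differences $\mathcal F(g_p)-\mathcal F(m_p)$ and $\mathcal F(g_{KE})-\mathcal F(g_C)$ is $O(\ep^{1+\delta})$ in its own metric, on a region of volume $O(\ep)$. Both statements now follow, using the volume of $g_{KE}$ from Lemma \ref{l1.1}.
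\end{proof}

\section{Variation of $V$ and Stability.}

We now perturb one of the metrics $g_p$ to an Einstein metric. The first task is to show that, to second order, the two parameters of the neck are the only directions in which the action is nearly constant. Norms and inner products without subscript are those of $L^2(g_p)$.

Let $\beta h=\delta h+\frac12d\tr h$ be the Bianchi operator. Let $L=\nabla^*\nabla-2\mathring R$ be the Einstein operator on symmetric 2-tensors, and put $Q(h)=\la Lh,h\ra$. Let $\xi_1,\xi_2$ be the $g_p$-trace-free parts of
$$\frac{2\ep^2\chi}{\rho^2}(e^0\otimes e^0-e^1\otimes e^1),\qquad
\frac{2\ep^2\chi}{\rho^2}(e^0\otimes e^1+e^1\otimes e^0).$$
Without the cutoff, these tensors are transverse-traceless on \eqref{e1.9}, and describe the length and twist deformations of the collar.

Set $\partial_1=\ep\partial_\ep$ and $\partial_2=\pi\ep^{-1}\partial_\theta$. To differentiate at $\theta=\theta_0$, identify the nearby manifolds by rotating $Y\times\{x\}$ through the angle $(\theta-\theta_0)a(x)$. This adds $(\theta-\theta_0)da$ to the form $\eta+a\alpha$. Differentiating \eqref{e1.7} then gives $\partial_jg_p=\xi_j+O(\ep^{5/2}\rho^{-2})$ and $\partial_j\xi_i=O(\ep^2\rho^{-2})$. Therefore, for a constant $c_1>0$,
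\begin{equation}\label{e2.1}
\la\xi_i,\xi_j\ra=c_1\ep(\delta_{ij}+o(1)),\qquad
\|\partial_jg_p-\xi_j\|_{H^1}+\|\beta\xi_j\|=o(\sqrt\ep),\qquad
\|\partial_j\xi_i\|\leq C\sqrt\ep .
\end{equation}

\begin{proposition}\label{p2.1}
There is $c>0$ such that, for $|f|$ large and all $h$ orthogonal to $\xi_1$ and $\xi_2$,
\begin{equation}\label{e2.2}
Q(h)\geq c\|h\|^2_{H^1}.
\end{equation}
\end{proposition}

\begin{proof}
Since the curvature is bounded, a bound $Q(h)\geq c\|h\|^2$ always implies one of the form \eqref{e2.2}. We treat the neck and the K\"ahler pieces separately.

\emph{The neck.} Suppose that $h$ is supported in $|x|<x_1$, where $x_1$ is small but fixed. We may replace $g_p$ by $m_p$, which is invariant under the circle action, and decompose $h$ into Fourier modes. On the non-zero modes, the derivative along the fiber gives $Q(h)\geq(cx_1^{-2}-C)\|h\|^2$. On invariant tensors, $Q$ agrees with the form of the product \eqref{e1.9}, up to an error at most $C(x_1+\sqrt\ep)\|h\|^2_{H^1}$.

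The product form splits according to the type of $h$. We use Hardy's inequality
$$\int\rho^2v_x^2\,dx\geq\frac14\int v^2dx .$$
On multiples of the metrics of the two factors, $\mathring R=-1$. On mixed tensors, $\mathring R=0$. On trace-free tensors tangent to $D$, $\mathring R=1$, while $\int_D|\nabla^Dh|^2\geq2\int_D|h|^2$ by the Bochner formula. So in all these cases $Q(h)\geq\frac14\|h\|^2$. For either component $v$ of a trace-free tensor tangent to the collar, the form is
$$\int|\nabla^Dv|^2+\rho^2v_x^2+\Big(\frac{4x^2}{\rho^2}-2\Big)v^2
=\int|\nabla^Dv|^2+\Big(\rho v_x+\frac{2x}{\rho}v\Big)^2 .$$
After scaling $x$, this form on $D\times\mathbb R$ is independent of $\ep$. It is non-negative, its essential spectrum begins at $9/4$, and its kernel is spanned by $\rho^{-2}$. Since $\chi\rho^{-2}$ differs from $\rho^{-2}$ by a relative error $o(1)$ in $L^2$, we obtain \eqref{e2.2} for tensors supported in the neck.

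\emph{The K\"ahler pieces.} The same computation with $\ep=0$ shows that $Q$ is coercive on the end of $(S\setminus D,g_{KE})$, with no orthogonality condition. So the essential spectrum of $L$ is positive. By Koiso's formulas \cite[Ch.\ 12H]{Be}, $L$ acts on Hermitian tensors as the Hodge Laplacian of $(1,1)$-forms plus 2. It acts on skew-Hermitian tensors as a positive multiple of the $\bar\partial$-Laplacian of $(0,1)$-forms with values in $T^{1,0}$. Thus $Q$ is coercive on $S\setminus D$, provided that every $L^2$ harmonic form $\mu$ of the latter type vanishes.

This follows from \eqref{e0.3} and the $L^2$ Dolbeault lemma, cf.\ \cite{Z}, \cite{F}, as follows. In a local uniformizing chart, $T_S(-\log D)$ has the frame $\partial_z,w\partial_w$, with lengths comparable to $1$ and $|\log|w||^{-1}$. The volume form is comparable to $|w|^{-2}|\log|w||^{-2}$ times Lebesgue measure. Hence in this frame the $d\bar z$ coefficients of $\mu$ are in $L^2_{loc}$, and the $d\bar w$ coefficients are in $L^1_{loc}$. Cutting off near $w=0$ shows that $\mu$ is a $\bar\partial$-closed current on $S$. By \eqref{e0.3}, $\mu=\bar\partial v$ for an $L^1$ section $v$ of $T_S(-\log D)$, smooth away from $D$.

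Now on a punctured disc with the Poincar\'e metric, the $\bar\partial$-equation is solvable, with an $L^2$ estimate, for the weight $|\log|w||^{n}$ whenever $n\neq1$, \cite[\S 6]{Z}. Here $n=0$ or $-2$. Such a solution is also a distributional solution across the puncture. On almost every disc $z=const$, it therefore differs from $v$ by a holomorphic function, which is controlled by its values on a fixed annulus. Integrating over $z$ gives $v\in L^2(g_{KE})$. By completeness, $\|\mu\|^2=\la v,\bar\partial^*\mu\ra=0$.

\emph{Patching.} Choose $\psi_1^2+\psi_2^2=1$, with $\psi_1$ supported in $|x|<x_1$ and equal to 1 on $|x|\leq x_2$. If $x_2$ is small but fixed, the gradients of the $\psi_i$ may be made as small as we wish. For $|f|$ large, $\psi_1h$ is orthogonal to the $\xi_j$, and $g_p=g_{KE}$ on the support of $\psi_2$. The result follows from the identity
$$Q(h)=\sum_iQ(\psi_ih)-\sum_i\int|\nabla\psi_i|^2|h|^2 .$$
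\end{proof}

We turn to the proof of Theorem \ref{t0.1}. Consider the gauge-fixed action
$$F_p(h)=\cS(g_p+h)-\tfrac12\|\beta h\|^2 ,$$
where $\beta$ is taken with respect to $g_p$. Write $\hat h=h-\frac12(\tr h)g_p$, so that $\beta h=\delta\hat h$. Define $\Phi_p$ by
$$dF_p(h)\,h'=-\la\Phi_p(h),\hat h'\ra .$$
This is a quasilinear operator of second order. By the formula for the variation of the Ricci curvature \cite[1.174]{Be},
\begin{equation}\label{e2.3}
\Phi_p(h)=E(g_p)+\tfrac12Lh+E(g_p)*h+N(h),
\end{equation}
where $N(h)$ consists of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $h*h$, with bounded coefficients depending smoothly on $h$.

As in \cite{FP}, we combine integral and pointwise estimates. Put
$$\|h\|_{\mathcal X}=\ep^{-1/2}\|h\|_{H^2}+\|h\|_{C^{2,1/2}},\qquad
\|w\|_{\mathcal Y}=\ep^{-1/2}\|w\|+\|w\|_{C^{0,1/2}}.$$
The H\"older norms are computed on the lifts of balls of a fixed small radius by the exponential map. Proposition \ref{p1.2} gives $\|E(g_p)\|_{\mathcal Y}\leq C\ep^{3/4}$. For small $h,h'$, we have
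$$\|N(h)-N(h')\|_{\mathcal Y}\leq C(\|h\|_{\mathcal X}+\|h'\|_{\mathcal X})\|h-h'\|_{\mathcal X}.$$

By Proposition \ref{p2.1}, for each $w$ there are unique $h\perp\xi_1,\xi_2$ and $\lambda\in\mathbb R^2$ with $Lh=w+\sum\lambda_i\xi_i$, and $\|h\|_{H^1}\leq C\|w\|$. Pairing with $\xi_i$ gives $|\lambda|\leq C\ep^{-1/2}\|w\|$. By the lower volume bound, the $L^2$ norm of $h$ on a lifted ball is at most $C\ep^{-1/2}\|h\|$. Local elliptic estimates then give
$$\|h\|_{\mathcal X}+|\lambda|\leq C\|w\|_{\mathcal Y}.$$
The contraction principle now yields a tensor $h_p$, depending smoothly on $p$, with
\begin{equation}\label{e2.4}
\Phi_p(h_p)=\sum\lambda_i(p)\xi_i,\qquad h_p\perp\xi_1,\xi_2,\qquad\|h_p\|_{\mathcal X}\leq C\ep^{3/4}.
\end{equation}
It is smooth by elliptic regularity. Since $\|\partial_jg_p\|_{\mathcal X}$ and $\|\partial_j\xi_i\|_{\mathcal X}$ are bounded, differentiating \eqref{e2.4} also gives $\|\partial_jh_p\|_{\mathcal X}\leq C$. Set
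$$G_p=g_p+h_p,\qquad\Lambda(p)=F_p(h_p).$$

\begin{lemma}\label{l2.2}
For $|f|$ large, if $p$ is a critical point of $\Lambda$, then $\beta h_p=0$ and $G_p$ is Einstein.
\end{lemma}

\begin{proof}
Write $h=h_p$, and let $Z$ be the vector field dual to $\beta h$. Test \eqref{e2.4} with the variation $\cL_ZG_p$, along which $\cS$ is constant. This gives
$$\la Z,\beta\cL_ZG_p\ra=\sum\lambda_i\la\xi_i,\cL_ZG_p\ra .$$
We have $\beta\cL_Zg_p=\nabla^*\nabla Z-\Ric(Z)$. After an integration by parts, the term $\la Z,\beta\cL_Zh\ra$ is bounded by $C\|h\|_{C^1}\|Z\|^2_{H^1}$. Hence
\begin{equation}\label{e2.5}
\|\beta h\|_{H^1}\leq C\sqrt\ep\,|\lambda| .
\end{equation}

Now regard $F_p(h)$ as a function of the metric $G_p$ and of the background $g_p$. The background enters only through $\beta h=\beta G_p$ and its norm. Differentiating,
$$\partial_j\Lambda=-\sum_i\lambda_i\la\xi_i,\partial_jg_p+\partial_jh\ra+r_j,\qquad
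|r_j|\leq C\|\beta h\|\big(\|\beta\partial_jg_p\|+\|h\|_{H^1}\big).$$
By \eqref{e2.1}, \eqref{e2.4} and \eqref{e2.5}, $r_j=o(\ep)|\lambda|$. Differentiating the relation $\la\xi_i,h\ra=0$ shows that $|\la\xi_i,\partial_jh\ra|\leq C\sqrt\ep\|h\|=o(\ep)$. Thus
$$\partial_j\Lambda=-c_1\ep\big(\lambda_j+o(1)|\lambda|\big).$$
So $\lambda=0$ at a critical point. Then $\beta h=0$ by \eqref{e2.5}, and \eqref{e2.4} says that $G_p$ is a critical point of $\cS$.
\end{proof}

Both $\|E(g_p)\|$ and $\|h_p\|_{H^2}$ are $O(\ep^{5/4})$, so that $\Lambda(p)=\cS(g_p)+O(\ep^{5/2})$. Writing $\ep=\tau\ep_0$, Proposition \ref{p1.2} gives
\begin{equation}\label{e2.6}
-\frac{\Lambda(p)}{8\pi^2}=(K_S+D)^2-d\,\ep_0^2\big(\tau^2-\tfrac23\tau^3+o(1)\big).
\end{equation}
The function $\tau^2-\frac23\tau^3$ has its maximum $\frac13$ at $\tau=1$, and takes the values $\frac16$ and $0$ at the endpoints $\tau=\frac12,\frac32$. So $\Lambda$ attains its maximum at an interior point $p_*$ of the annulus. By Lemma \ref{l2.2}, the metric $g_f=G_{p_*}$ is Einstein, with $\Lambda(p_*)=-2\vol(X_f,g_f)$. Then \eqref{e2.6} gives \eqref{e0.4}, and \eqref{e2.4} gives the convergence to $g_{KE}$. The next result completes the proof of Theorem \ref{t0.1}.

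\begin{proposition}\label{p2.3}
For $|f|$ large, the metric $g_f$ is stable.
\end{proposition}

\begin{proof}
By \eqref{e2.1} and \eqref{e2.4}, each metric $G$ near $g_f$ determines a unique $p=p(G)$ near $p_*$ for which $G-g_p$ is orthogonal to $\xi_1,\xi_2$. Define
$$\mathcal T(G)=\big(\beta G,\ \tr(G-G_p)\big),$$
where both operators are those of $g_p$, with $p=p(G)$. By \eqref{e2.2} and \eqref{e2.3}, the Hessian of $F_p$ at any $C^2$-small tensor is negative on trace-free tensors orthogonal to the $\xi_i$. By \eqref{e2.4}, $dF_p(h_p)$ vanishes on such tensors. Therefore
\begin{equation}\label{e2.7}
\mathcal T(G)=0\quad\Longrightarrow\quad\cS(G)=F_p(G-g_p)\leq\Lambda(p)\leq\Lambda(p_*)=\cS(g_f).
\end{equation}

We claim that every $g'$ sufficiently close to $g_f$ can be brought into $\mathcal T^{-1}(0)$ by a small diffeomorphism and conformal change. Consider the map
$$(Z,v)\mapsto\mathcal T\big(e^v\exp(Z)^*g'\big).$$
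For $g'=g_f$, compare its linearization at $0$ with the operator
\begin{equation}\label{e2.8}
(Z,v)\mapsto\big(\beta(\cL_Zg+vg),\ 2\operatorname{div}Z+4v\big),\qquad g=g_{p_*},
\end{equation}
from $H^1\times L^2$ to $H^{-1}\times L^2$. The difference has norm $o(1)$. Indeed, $h_{p_*}$ is small in $C^1$. Moreover, for $(Z,v)$ of unit norm, \eqref{e2.1} gives $\la\xi_i,\cL_Zg_f+vg_f\ra=o(\sqrt\ep)$. Hence the variation of $p(G)$ has components $o(\ep^{-1/2})$ in the basis $\partial_j$, while $\partial_jg_p$ and $\partial_jh_p$ have $H^1$ norm $O(\sqrt\ep)$.

On eliminating $v$, the operator \eqref{e2.8} reduces to $Z\mapsto\delta(\cL_Zg)^\circ$, where $\circ$ denotes the trace-free part. This is elliptic and uniformly invertible, since
$$\|(\cL_Zg)^\circ\|^2=\int2|\nabla Z|^2+(\operatorname{div}Z)^2-2\Ric(Z,Z).$$
So the linearization is invertible. By elliptic regularity, it is also invertible from $C^{3,1/2}\times C^{2,1/2}$ to $C^{1,1/2}\times C^{2,1/2}$. The implicit function theorem, with $g'\in C^\infty$ as parameter, proves the claim.

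The infimum of $\cS$ over a conformal class of Yamabe constant $y<0$ is $-y^2/8$. For the class of $g_f$, it is attained at $g_f$. Hence \eqref{e2.7} shows that the Yamabe constant of $g'$ is at most that of $g_f$.
\end{proof}

\section{A Simply Connected Example.}

To prove Theorem \ref{t0.2}, we need an admissible pair with $M$ simply connected. A rigid configuration is provided by the Ceva arrangement of order 7, one of the line arrangements used by Hirzebruch \cite{H}, together with a Klein quartic.

Let $\zeta=e^{2\pi i/7}$. In $\mathbb{CP}^2$, with coordinates $[x:y:z]$, consider the 21 lines
$$L_i:\ x=\zeta^iy,\qquad L'_j:\ y=\zeta^jz,\qquad L''_k:\ z=\zeta^kx,\qquad i,j,k\in\mathbb Z_7 .$$
They meet at the three coordinate vertices $v_x,v_y,v_z$, and at 49 triple points, one for each solution of $i+j+k=0$. Define $\gamma_1,\gamma_0$ by
$$t^3+\gamma_1t+\gamma_0=(t-1)(t-\zeta)(t+1+\zeta),$$
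and let $C$ be the curve
\begin{equation}\label{e3.1}
y^3z+\gamma_1x^3y+\gamma_0z^3x=0 .
\end{equation}
Since $\gamma_0\gamma_1\neq0$, this is the Klein quartic up to a diagonal change of coordinates. So $C$ is smooth, of genus 3.

At a triple point with $z=1$, the left side of \eqref{e3.1} equals $x(t^3+\gamma_1t+\gamma_0)$, where $t=x^2y/z^3$. Hence $C$ contains the three vertices and the 14 triple points with $t\in\{1,\zeta\}$. Two of the latter lie on each line. On any of the lines, with its vertex placed at infinity, \eqref{e3.1} restricts to a cubic without quadratic term. Two roots of this cubic are distinct seventh roots of unity, so the third has modulus different from 0 and 1. Thus each line meets $C$ transversally, in a vertex, two triple points, and one point lying on no other line.

Now discard the four lines $L_0,L_1,L_4,L'_0$, and call the other 17 lines \emph{retained}. Every triple point lies on at least two retained lines, with three exceptions:
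$$q_0=L_0\cap L'_0,\qquad q_4=L_4\cap L'_0,\qquad o=L_1\cap L'_0 .$$
Each of these lies on one retained line. The points $q_0,q_4$ lie on $C$, while $o$ does not.

Let $\tilde S$ be the blow-up of $\mathbb{CP}^2$ at the three vertices and the 48 triple points other than $o$. The strict transforms $\Gamma_1,\dots,\Gamma_{17}$ of the retained lines are disjoint. They have $\Gamma_n^2=-m_n$, where $m_n=6$ for the line through $o$ and $m_n=7$ for the others. Each meets the strict transform $\tilde C$ once, transversally, and $\tilde C^2=16-17=-1$. Let $S$ be obtained by contracting the $\Gamma_n$, and let $D$ be the image of $\tilde C$. The singular points have the local form required in \S 0, with $\mathbb Z_{m_n}$ acting by scalars.

\begin{proposition}\label{p3.1}
The pair $(S,D)$ is admissible, and $\chi(M)=41$. Further, a regular fiber of $Y$ bounds a properly embedded disc $\Delta\subset M$ such that $M\setminus\Delta$ is simply connected.
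\end{proposition}

\begin{proof}
We have
$$d=-1+\tfrac{16}{7}+\tfrac16>0,\qquad\chi(M)=\chi(\tilde S)-\chi(\tilde C)-17=54+4-17=41 .$$

\emph{Ampleness.} Let $H$ be the class of a line, and $E_q$ the exceptional curve over $q$. The pullback of $K_S+D$ is
$$P=K_{\tilde S}+\tilde C+\sum_n\big(1-\tfrac1{m_n}\big)\Gamma_n
=H+\sum_{q\notin C}E_q+\sum_n\big(1-\tfrac1{m_n}\big)\Gamma_n ,$$
since this divisor is orthogonal to each $\Gamma_n$. If $q\notin C$, then $P\cdot E_q\geq-1+\frac53$. If $q\in C$, then $P\cdot E_q\geq\frac56$. On any irreducible curve other than the $E_q$ and $\Gamma_n$, the degree of $P$ is at least that of $H$. So $P$ is nef, it vanishes only on the $\Gamma_n$, and $P^2\geq P\cdot H>0$. By Nakai's criterion, $K_S+D$ is ample.

\emph{Rigidity.} Let $\tilde T=T_{\tilde S}(-\log(\tilde C+\sum\Gamma_n))$. Its direct image is $T_S(-\log D)$, so by the Leray sequence it suffices to show that $H^1(\tilde T)=0$. All 18 curves have negative square. Hence $H^1(\tilde T)$ is a subspace of $H^1(T_{\tilde S})$. It consists of the first order motions of the 51 points, modulo projective transformations, which $C$ and the retained lines can follow with all incidences preserved.

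We may suppose that such a motion fixes the three vertices. Let $u_i,u'_j,u''_k$ be the logarithmic derivatives of the slopes of the retained lines. The triple points give
$$u_i+u'_j+u''_{-i-j}=0,\qquad i\in\{2,3,5,6\},\quad j\neq0 .$$
Comparing $i=2$ and $i=3$, the difference $u''_k-u''_{k-1}$ has a common value $r$ for six of the seven values of $k$. For the seventh it is therefore $-6r$. Then $u''_k-u''_{k-2}$ equals $2r$ five times and $-5r$ twice. But comparing $i=3$ and $i=5$ shows that it takes one value six times. So $r=0$, and $u''$, $u'$, $u$ are constant. After a diagonal transformation, all retained lines are fixed. Hence so are all the points, except possibly $q_0$ and $q_4$.

The motion of $C$ is then a section of $\mathcal O_C(4)$ vanishing at the three vertices and at twelve triple points. The coordinate lines give the relations
$$H\sim3v_z+v_y\sim3v_x+v_z\sim3v_y+v_x$$
on $C$, and the function $t$ has divisor $7v_z-7v_y$. The 14 triple points on $C$ form two fibers of $t$. So the section belongs to the divisor class
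$$4H-v_x-v_y-v_z-14v_z+q_0+q_4\sim v_y+q_0+q_4-2v_x .$$
Suppose this class is effective. Then $v_y+q_0+q_4$ moves in a pencil of degree 3, one member of which contains $2v_x$. On a smooth quartic, such a pencil is cut out by the lines through a point $q\in C$. This point lies on the tangent at $v_x$, so $q=v_x$ or $q=v_z$. But then the line through $q$ and $v_y$ is a coordinate line, and does not contain $q_0$. This contradiction shows that $C$ is fixed. Finally, $q_0$ and $q_4$ are fixed, being transverse intersections of $C$ with retained lines.

\emph{The disc.} The strict transforms of $L_0$ and $L_4$ are disjoint from each other and from the $\Gamma_n$. Each meets $\tilde C$ once. Let $\Delta$ be the disc in $M$ given by $L_4$. Since $\tilde S$ is simply connected, $\pi_1(M\setminus\Delta)$ is normally generated by the meridians of $C$, of $L_4$, and of the retained lines. The meridian of $C$ is trivial, as it bounds the disc given by $L_0$.

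The punctured curve $E_q$ now shows that, if two lines through a blown-up triple point $q$ have trivial meridians, then so does the third. The meridians of $L_0$, $L_1$ and $L'_0$ are trivial, since these lines have not been removed. Using points on $L_0$ and $L_1$ alternately, we find in turn that the meridians of
$$L''_0,\ L'_6,\ L''_1,\ L'_5,\ \dots,\ L'_1,\ L''_6$$
are trivial. The point $o$ is not used in this chain. The meridians of all the $L_i$ are then trivial as well.
\end{proof}

It follows that every $X_f$ is simply connected, with $\chi=82$ and signature 0. Thus $b^\pm=40$. We next show that infinitely many of these manifolds are diffeomorphic. The argument is a form of the observation of Baykur and Sunukjian \cite{BS} that a logarithmic transform is undone by a single stabilization.

\begin{lemma}\label{l3.2}
Let $f_1$ be dual to a non-separating simple closed curve $c\subset D$. If $n$ is even, then $X_{nf_1}$ is diffeomorphic to $X_0$.
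\end{lemma}

\begin{proof}
We may suppose that $c$ avoids the orbifold points and the image of $\partial\Delta$. Let $T\subset Y\subset X_0$ be the torus over $c$. Let $\ell$ be the class of the fiber and $\mu$ the meridian of $T$, on the boundary of a tubular neighborhood of $T$. After an isotopy, $\phi_{nf_1}$ is supported near $T$. So, with a suitable choice of signs, $X_{nf_1}$ is obtained from $X_0$ by removing the neighborhood of $T$ and refilling it with meridian $\mu_n=\mu+n\ell$.

The double of $\Delta$ is a 2-sphere with trivial normal bundle, disjoint from $T$. By Proposition \ref{p3.1}, its complement in each $X_{nf_1}$ is simply connected. Perform surgery on this sphere in $X_0$, and remove the neighborhood of $T$. Call the result $U$, and write $U(\nu)$ for its filling with meridian $\nu$. Then $U(\mu_n)$ is simply connected, and $X_{nf_1}$ is obtained from it by surgery on a circle.

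Write $\partial U=T^2\times c$, where $T^2$ is spanned by $\mu$ and $\ell$. For a basis $\nu,\nu'$ of $H_1(T^2,\mathbb Z)$, define a closed manifold $U(\nu,\nu')$ as follows. Divide $c$ into two arcs, and collapse the circles $\nu$ over one arc and the circles $\nu'$ over the other. This is the result of surgery on $U(\nu)$, along a circle of class $\nu'$ in the core torus. Adding $\nu$ to $\nu'$ changes the framing by the generator of $\pi_1(SO(3))$. Hence
$$U(\nu',\nu)\cong U(\nu,\nu')\cong U(\nu,2\nu\pm\nu').$$
Since $n$ is even and $\mu_{j-1}=2\mu_j-\mu_{j+1}$, it follows that
$$U(\mu_n,\ell)\cong U(\mu_0,\ell),\qquad U(\mu_n,\mu_{n+1})\cong U(\mu_0,\mu_1).$$

All circles in a simply connected 4-manifold are isotopic. So $X_{nf_1}$ and $X_0$ both belong to the pair $U(\mu_0,\ell)$, $U(\mu_0,\mu_1)$. These are the connected sums of $U(\mu_0)$ with the two $S^2$-bundles over $S^2$, and are diffeomorphic unless exactly one of them is spin. Finally, $X_{nf_1}$ is spin if and only if $X_0$ is, because $\mu_n\equiv\mu_0$ mod 2.
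\end{proof}

We can now prove Theorem \ref{t0.2}, with $X=X_0$. Since $d>0$, the domain $M$ may be taken to be strictly pseudoconvex. By Bogomolov and de Oliveira \cite{BO}, such a surface is diffeomorphic to a Stein domain, possibly blown up. So $M$ has a decomposition into handles of index at most 2. The double $X=\partial(M\times[0,1])$ is therefore obtained from $S^4$ by surgeries of codimension at least 3, and admits positive scalar curvature by \cite{GL}.

On the other hand, Theorem \ref{t0.1} and Lemma \ref{l3.2} give a stable Einstein metric $g_{nf_1}$ on $X$ for every large even $n$. By \eqref{e0.4}, the volumes are strictly less than $4\pi^2(K_S+D)^2$ and converge to this number. Hence they take infinitely many values. \qed

\bigskip

\end{document}
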